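\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{rmm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{eg}[lem]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\newcommand\Zb{\mathbb{Z}}
\newcommand\Qb{\mathbb{Q}}
\newcommand\Rb{\mathbb{R}}
\newcommand\Cb{\mathbb{C}}
\newcommand\Pb{\mathbb{P}}
\newcommand\Xc{\mathcal{X}}
\newcommand\Oc{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}

\title{Uniform boundedness of finite orbits on Wehler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a non-degenerate surface of degree $(2,2,2)$ in $(\Pb^1)^3$ the number of points with finite orbit under the three natural involutions is bounded by an absolute constant, unless the surface comes from the addition law of an elliptic curve. This settles the uniform boundedness question of Fuchs, Litman, Silverman and Tran. The result is deduced from a uniform bound for a class of group actions on families of projective varieties of any dimension.
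\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The free product
\[
\Lambda=\langle\sigma_1,\sigma_2,\sigma_3\,|\,\sigma_1^2=\sigma_2^2=\sigma_3^2=1\rangle
\]
acts on surfaces given by an equation of degree two in each of three variables $x_1,x_2,x_3$. The generator $\sigma_i$ keeps two coordinates and exchanges the two roots of the equation in $x_i$. A point or a subvariety will be called \emph{periodic} if its orbit is finite.

A \emph{Wehler surface} is the zero scheme $X\subset(\Pb^1)^3$ of a non-zero complex form of degree $(2,2,2)$. When smooth, it is a K3 surface; we allow singularities. We call $X$ \emph{non-degenerate} if it contains no line parallel to a coordinate axis. The three projections $X\to\Pb^1\times\Pb^1$ are then finite double covers, and the $\sigma_i$ are automorphisms. Non-degenerate surfaces are parametrized by a Zariski open set $\mathcal{B}\subset\Pb^{26}$, and $\Lambda$ acts on the total space of this family.

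\begin{lem}\label{basic}
Let $X$ be non-degenerate and let $\ell_i$ be the class of $x_i^*\Oc(1)$. For $\{i,j,l\}=\{1,2,3\}$ one has
\begin{equation}\label{classes}
\sigma_i^*\ell_i=-\ell_i+2\ell_j+2\ell_l,\qquad \sigma_i^*\ell_j=\ell_j .
\end{equation}
The surface $X$ contains no periodic curve, and it is integral and normal.
\end{lem}
\begin{proof}
Write the equation as $ax_i^2+bx_i+c=0$, where $a,b,c$ are forms of degree $(2,2)$ without common zero. The unordered pair $\{x_i,x_i\circ\sigma_i\}$ defines a map $X\to\mathrm{Sym}^2\Pb^1=\Pb^2$, equal to $(a:b:c)$. Pulling back $\Oc(1)$ gives (\ref{classes}).

Let $C$ be the sum of the curves in a finite orbit and put $d_i=\ell_i\cdot C$. By (\ref{classes}), $d_i=d_j+d_l$ for each $i$. Hence $d_1+d_2+d_3=0$, which contradicts the ampleness of $\ell_1+\ell_2+\ell_3$.

Every component of $X$ has positive degree in each variable. If $X$ were not integral, it would thus contain a surface $ax_1+b=0$ with $a,b$ of degree $(1,1)$, and a common zero of $a$ and $b$ would give a forbidden line. Finally, the singular locus is invariant, hence finite, so the hypersurface $X$ is normal.
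\end{proof}

The best understood action of $\Lambda$ is the one on the affine cubics
\[
x_1x_2x_3+x_1^2+x_2^2+x_3^2=\omega_1x_1+\omega_2x_2+\omega_3x_3+\omega_0,
\]
whose closures are degenerate Wehler surfaces. Its finite orbits govern the algebraic solutions of Painlev\'e~VI. They were determined by Lisovyy and Tykhyy \cite{LT}, after a special case had been treated by Dubrovin and Mazzocco \cite{DM}. Whatever the parameters, a finite orbit has at most $72$ points, with one exception. This is the Cayley cubic, parametrized by $x_i=-t_i-t_i^{-1}$ with $t_1t_2t_3=1$.

Fuchs, Litman, Silverman and Tran \cite{FLST} studied the corresponding problem for K3 surfaces. On some members of the family
\begin{equation}\label{mk3}
M_\lambda:\quad x_1^2+x_2^2+x_3^2+x_1^2x_2^2x_3^2+\lambda x_1x_2x_3=0,\qquad\lambda\in\Cb^*,
\end{equation}
they found sets of as many as $288$ periodic points. They asked \cite[Question~1.3]{FLST} whether the number of periodic points of $M_\lambda$ is bounded independently of $\lambda$, and more generally whether a single bound works for all non-degenerate surfaces. We show that the first answer is yes. The second answer is yes with exactly one family of exceptions, the elliptic counterpart of the Cayley cubic.

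\begin{eg}\label{sum}
Let $E$ be an elliptic curve and put
\[
J_E=\{(P_1,P_2,P_3)\in E^3\,|\,P_1+P_2+P_3=0\}.
\]
Choose three even functions $y_i:E\to\Pb^1$ of degree two. The image of $J_E$ under $(y_1,y_2,y_3)$ will be called a \emph{summation surface}. After M\"obius transformations of the coordinates, each $y_i$ is the function $x$ on a model $y^2=x^3+\alpha x+\beta$, and the image is given by Semaev's polynomial \cite{Se}:
\[
(x_1-x_2)^2x_3^2-2\bigl[(x_1+x_2)(x_1x_2+\alpha)+2\beta\bigr]x_3+(x_1x_2-\alpha)^2-4\beta(x_1+x_2)=0 .
\]
This Wehler surface is non-degenerate because the maps $(y_i,y_j)$ are finite on $J_E$. The involution $\sigma_1$ is induced by $(P_1,P_2,P_3)\mapsto(P_3-P_2,P_2,-P_3)$, and similarly for $\sigma_2,\sigma_3$. So torsion points of $J_E$ give periodic points. There are no others, since $\sigma_2\sigma_3$ lifts to the map that fixes $P_1$ and translates $P_2$ by $-2P_1$, and symmetrically for the other indices.
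\end{eg}

For one surface at a time, finiteness is due to Cantat and Dujardin \cite{CD}. They proved that a group of automorphisms of a compact K\"ahler surface other than a torus has finitely many periodic points if it contains a parabolic element and preserves no curve. Over number fields they showed that, for groups with both parabolic and loxodromic elements, Zariski dense finite orbits occur only on quotients of abelian surfaces. They also proved that a very general Wehler surface has no finite orbit. None of these results gives a bound that is independent of the surface.

\begin{rmk}
Theorems of relative Manin--Mumford type were applied to finite orbits by Corvaja, Tsimerman and Zannier \cite{CTZ} for surfaces with two elliptic fibrations, and in \cite{DT,DTA} for varieties with two abelian fibrations. In particular, the passage from dense finite orbits to isogenies, and from isogenies to isotriviality, appears in the recent paper \cite{DTA}. Two fibrations impose too few conditions once the surface is allowed to move with many parameters. We use infinitely many fibrations at once, and we also have to analyse the isotrivial case, where the exceptions lie.
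\end{rmk}

\noindent\textbf{Idea of the proof}. We follow the strategy of \cite{LT}. On a cubic, the product of two involutions rotates each conic of a pencil, and a finite orbit forces the angle to be a rational multiple of $\pi$. Neighbouring points of the orbit then produce more roots of unity than there are parameters. The classification of vanishing sums of roots of unity bounds their orders, except on the Cayley cubic.

On a Wehler surface the conics become curves of genus one and the roots of unity become torsion points. We impose one torsion condition for each conjugate of $\sigma_2\sigma_3$, treat the coefficients of the equation as further unknowns, and replace vanishing sums by the relative Manin--Mumford theorem of Gao and Habegger \cite{GH}. If the conditions have a Zariski dense set of solutions in a subfamily, the conjugate fibrations can involve only finitely many isogeny classes. They are then all trivialized by a single finite cover, and this cover turns out to be an abelian surface. As in the proof of the uniform Manin--Mumford theorem in \cite{GH}, Noetherian induction converts non-density into a uniform bound.
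\vspace{0.1cm}

The argument works in any dimension, and Section~2 carries it out in that generality (Theorem~\ref{main}). In Section~3 we deduce that there is an absolute constant $N$ such that every non-degenerate Wehler surface other than a summation surface has at most $N$ periodic points (Theorem~\ref{wehler}). It follows that the surfaces having a finite orbit form a proper Zariski closed subset of $\mathcal{B}$. We also obtain a uniform bound for arbitrary smooth families of surfaces (Theorem~\ref{surfaces}). Our constants are not effective, and in contrast with \cite{LT} we do not list the sporadic orbits.

\section{Finite orbits in families}
\subsection{Lorentzian actions}
Let $p:\Xc\to B$ be a projective morphism of complex quasi-projective varieties, and let $\Gamma$ be a finitely generated group acting on $\Xc$ and preserving every fibre $X_b$. Subvarieties are understood to be closed and irreducible. We write $N^1(\Xc/B)$ for the quotient of $\Pic(\Xc)\otimes\Rb$ by the classes that have degree zero on all curves in fibres. A relation in this space remains a numerical equivalence after base change and on geometric generic fibres.

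\begin{defn}\label{lor}
The action is \emph{Lorentzian} if there are an element $g\in\Gamma$ and a morphism $\pi:\Xc\to\Pb^m$ with $\pi\circ g=\pi$ that have the following properties. Let $L$ be the class of $\pi^*\Oc(1)$ and let $W\subset N^1(\Xc/B)$ be the span of its $\Gamma$-orbit. Then
\begin{itemize}
\item $W$ carries a $\Gamma$-invariant quadratic form $q$ of signature $(1,\rho)$ with $\rho\geq2$, and $q(L)=0$;
\item $g^*$ is unipotent on $W$ and different from the identity.
\end{itemize}
An element $h\in\Gamma$ is \emph{transverse} if $h^*L$ is not proportional to $L$.
\end{defn}

We fix such an action for the rest of the section. Distinct isotropic lines in $W$ are never orthogonal, so $q(L,h^*L)\neq0$ for transverse $h$. The isometry $g^*$ fixes $L$ and is trivial on the definite space $L^\perp/\Rb L$. It is therefore an Eichler transvection, and there is $\mu\neq0$ such that
\begin{equation}\label{transv}
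(g^*-1)^2w=\mu\,q(w,L)\,L\qquad\text{for all }w\in W.
\end{equation}

\begin{lem}\label{dense}
A subgroup $\Gamma'\subset\Gamma$ of finite index acts irreducibly on $W$; in particular it contains a transverse element. A homogeneous $\Gamma'$-invariant polynomial of degree $d$ on $W$ is zero if $d$ is odd, and a multiple of $q^{d/2}$ if $d$ is even.
\end{lem}
\begin{proof}
Let $G_0$ be the identity component of the real Lie group obtained as the Zariski closure of the image of $\Gamma$ in $O(W,q)$. It lies in the Zariski closure of the image of $\Gamma'$, and it contains all conjugates of the unipotent element $g^*$. A non-zero $G_0$-stable subspace is not orthogonal to all the vectors $h^*L$, since these span $W$. By the conjugates of (\ref{transv}) it contains one of them. It is then not orthogonal to any other such line, so it contains them all. Thus $G_0$ acts irreducibly. A connected Lie subgroup of $SO(1,\rho)$ that acts irreducibly on $\Rb^{1,\rho}$ is the identity component of $SO(1,\rho)$ \cite[Theorem~1.1]{DO}. Both statements follow.
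\end{proof}

Let $Y$ be a periodic subvariety of dimension $d\geq1$ in a fibre, or in a geometric generic fibre. The lemma applies to the intersection number $w^d\cdot Y$ and gives a relation of Fujiki type:
\begin{equation}\label{fujiki}
w^d\cdot Y=c_Y\,q(w)^{d/2},\qquad w\in W,
\end{equation}
where $c_Y=0$ if $d$ is odd.

\begin{defn}
We call $Y$ \emph{null} if $c_Y=0$. We call $Y$ \emph{Kummer} if it is birational to a quotient $J/\Delta$, where $J$ is an abelian variety and $\Delta$ is a finite group of automorphisms of the variety $J$, in such a way that every element of some finite index subgroup of $\Gamma$ is induced by an automorphism of $J$ normalizing $\Delta$.
\end{defn}

If $W$ contains a class that is ample on a fibre, this fibre has no null subvarieties.

\subsection{Fibral suborbits}
We first look at the action of $g$ on one fibre of $\pi$. The first assertion below is well known, see \cite{Li,DHZ}.

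\begin{lem}\label{fibre}
Let $Z$ be a smooth projective variety over an algebraically closed field of characteristic zero. Let $H$ be a nef and big line bundle on $Z$, and let $g$ be an automorphism with $g^*H$ numerically equivalent to $H$. Then for some $n\geq1$ the closure of $\langle g^n\rangle$ in $\Aut(Z)$ is a connected algebraic group $G$. The map
\[
\varphi:G\to\Pic^0(Z),\qquad\gamma\mapsto\gamma^*H\otimes H^{-1}
\]
is a homomorphism, and every $G$-orbit has dimension at least $\dim\varphi(G)$. In particular, $\varphi(G)=0$ if $g$ has a periodic point.
\end{lem}
\begin{proof}
Put $e=\dim Z$. Choose an ample $\Theta$ and an integer $r$ such that $rH-\Theta$ is effective. The graph of $g^j$ has degree
\[
(\Theta+g^{j*}\Theta)^e\leq(rH+r\,g^{j*}H)^e=(2r)^eH^e .
\]
So the iterates of $g$ lie in finitely many components of the group scheme $\Aut(Z)$, which proves the first assertion. A morphism from a connected algebraic group to an abelian variety that sends $1$ to $0$ is a homomorphism. The stabilizer $G_z$ of a point acts faithfully on a sufficiently thick infinitesimal neighbourhood of $z$. Hence it is affine, and $\varphi(G_z)$ is finite. This gives $\dim G-\dim G_z\geq\dim\varphi(G)$. Finally, the $G$-orbit of a $g$-periodic point is finite.
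\end{proof}

Until the end of Subsection~\ref{sskummer} we fix an irreducible variety $B'$ mapping to $B$ and a subvariety $V\subset\Xc\times_BB'$ such that
\begin{itemize}
\item[(V1)] $V$ dominates $B'$, and its geometric generic fibre $Y$ is irreducible and of positive dimension;
\item[(V2)] $V$ is periodic, and periodic points are Zariski dense in $V$;
\item[(V3)] $Y$ is not null.
\end{itemize}
Our aim is to show that $Y$ is Kummer. By (V3), $\dim Y=2a$ is even. The variety $Y$ is defined over an algebraic closure $k$ of $\Cb(B')$. As an abstract field $k$ is isomorphic to $\Cb$, so theorems on complex varieties apply to it.

By Lemma~\ref{dense}, Definition~\ref{lor} is preserved when $\Gamma$ is replaced by a subgroup of finite index and $g$ by a power. We may thus assume that $V$ is invariant. We then replace $V$ by its functorial resolution \cite[Chapter~3]{Ko}, to which the action lifts. Now $V$ and $Y$ are smooth, and (V1)--(V3) still hold.

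Let $\tau:V\to T$ be the Stein factorization of $(p,\pi):V\to B'\times\Pb^m$, and let $T_k$ be the geometric generic fibre of $T\to B'$. Replacing $g$ by a power, we assume that $\tau\circ g=\tau$. We will use the fields
\[
F_0=\Cb(T)\subset K_0=\Cb(V),\qquad F=k(T_k)\subset K=k(Y).
\]
The generic fibre $Z$ of $\tau$ is smooth, projective and geometrically irreducible, and $F$ is algebraically closed in $K$.

\begin{lem}\label{trans}
One has $\dim T_k=\dim Z=a$. If $h$ is transverse, the map $(\tau,\tau\circ h):Y\to T_k\times T_k$ is dominant and generically finite. In particular $F\cap h^*F=k$.
\end{lem}
\begin{proof}
By (\ref{fujiki}),
\[
(xL+y\,h^*L)^{2a}\cdot Y=c_Y\bigl(2q(L,h^*L)\bigr)^ax^ay^a .
\]
So $L^j\cdot(h^*L)^{2a-j}\cdot Y$ is non-zero exactly for $j=a$. Its non-vanishing for $j=a$ shows that $(\tau,\tau\circ h)$ is generically finite. Then $\tau\circ h$ is generically finite on a general fibre of $\tau$, so the intersection number is also non-zero for $j=\dim T_k$. Hence $\dim T_k=a$, and the map is dominant. The fields $F$ and $h^*F$ are therefore algebraically independent over $k$.
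\end{proof}

Fix a transverse $h_0$ and put
\[
H=(\pi\circ h_0)^*\Oc(1),\qquad D=g^*H\otimes H^{-1}.
\]
By Lemma~\ref{trans}, $H$ is nef and big on $Z$. Let $C$ be a curve contracted by $\tau$. Since $L\cdot C=0$, formula (\ref{transv}) gives
\[
0\leq g^{n*}H\cdot C=H\cdot C+n\,D\cdot C\qquad\text{for all }n\in\Zb,
\]
whence $D\cdot C=0$. So Lemma~\ref{fibre} applies to the geometric generic fibre of $\tau$. We replace $g$ by the power that it provides, and redefine $D$ accordingly. Then $D$ defines an $F_0$-point
\[
s\in\Pic^0(Z),
\]
the bundle $g^{n*}H\otimes H^{-1}$ defines the point $ns$, and the Zariski closure of $\Zb s$ is an abelian subvariety $A\subset\Pic^0(Z)$ defined over $F_0$. Geometrically $A=\varphi(G)$. The point $s$ plays the role of the rotation angle in \cite{LT}.

Choose a dense open set $T^\circ\subset T$ over which $\tau$ is smooth, $A$ extends to an abelian subscheme of the relative $\Pic^0$, and $s$ extends to a section of it.

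\begin{lem}\label{torsion}
If $x\in V$ is $g$-periodic and $t=\tau(x)\in T^\circ$, then $s(t)$ is a torsion point.
\end{lem}
\begin{proof}
Lemma~\ref{fibre} applies to the fibre $\tau^{-1}(t)$. It shows that $g^{n*}H\cong H$ on this fibre for some $n\geq1$. This means that $ns(t)=0$.
\end{proof}

\subsection{Main technical lemma}
The arithmetic input of the paper is the following result.

\begin{rmm}[Gao and Habegger {\cite[Theorem~1.1]{GH}}]
Let $\mathcal{A}\to U$ be an abelian scheme of relative dimension $r\geq1$ over a smooth irreducible quasi-projective complex variety. Let $S\subset\mathcal{A}$ be a subvariety such that $\bigcup_{n\in\Zb}[n]S$ is Zariski dense in $\mathcal{A}$. If the torsion points of the fibres that lie on $S$ are Zariski dense in $S$, then $\dim S\geq r$.
\end{rmm}

For $h\in\Gamma$ let $(A_h,s_h)$ be the pull-back of $(A,s)$ under $\tau\circ h$. It is an abelian variety over $K_0$ with a $K_0$-point whose multiples are Zariski dense. For $\gamma\in\Gamma$ one has $\gamma^*A_h=A_{h\gamma}$.

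\begin{lem}\label{tech}
The simple factors of all the abelian varieties $A_h$, $h\in\Gamma$, belong to at most $\dim V$ isogeny classes. Here simplicity and isogeny are taken over $K_0$.
\end{lem}
\begin{proof}
Let $C_1,\ldots,C_n$ be pairwise non-isogenous simple abelian varieties over $K_0$ with surjective homomorphisms $\psi_i:A_{h_i}\to C_i$. Put
\[
c=\bigl(\psi_1(s_{h_1}),\ldots,\psi_n(s_{h_n})\bigr)\in C_1\times\cdots\times C_n .
\]
The identity component of the closure of $\Zb c$ is an abelian subvariety over $K_0$ that maps onto every $C_i$. It has each $C_i$ as an isogeny factor, so it is the whole product.

Choose a dense affine open set $U\subset V$ with $\tau(h_iU)\subset T^\circ$ for all $i$, over which the $C_i$ extend to abelian schemes and the $\psi_i$ to homomorphisms. If $x\in U$ has a finite $\Gamma$-orbit, then every point $h_i(x)$ is $g$-periodic. By Lemma~\ref{torsion}, $c(x)$ is torsion. Such points $x$ are dense in $U$ by (V2). The theorem of Gao and Habegger, applied to the image of the section $c$, gives $\dim V\geq\sum_i\dim C_i\geq n$.
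\end{proof}

\subsection{Isotriviality}
From now on we extend the constants to $k$, and regard $A$ as an abelian variety over $F$ and the $A_h$ as abelian varieties over $K$.

\begin{lem}\label{isotriv}
There is an abelian variety $A_0$ over $k$ that becomes isomorphic to $A$ over a finite extension of $F$. There is a finite Galois extension $\tilde K/K$ over which every $A_h$ is isomorphic to $A_0$, and to which every element of $\Gamma$ extends.
\end{lem}
\begin{proof}
The group $\Gamma$ acts by pull-back on the finite set of isogeny classes of Lemma~\ref{tech}. By Lemma~\ref{dense}, some transverse $h$ acts trivially on this set. Then $A_h=h^*A_1$ is isogenous to $A_1$. By Lemma~\ref{trans}, the fibres of $A$ at $t$ and $t'$ are isogenous for all $(t,t')$ in a dense open subset of $T_k\times T_k$. Fix a general $t'$ and choose a polarization of $A$. An isogeny class contains only countably many polarized abelian varieties, while $k$ is uncountable. So the map from an open subset of $T_k$ to the moduli space is constant. This proves the first statement.

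Each $A_h$ is now a twist of $A_0$ by a homomorphism $\chi_h:\Gal(\bar K/K)\to\Aut(A_0)$ with finite image. The Galois group acts on the rational $2$-adic Tate module of $A_h$ through $\chi_h$, and the kernel of this action is $\ker\chi_h$. By Lemma~\ref{tech}, all these Tate modules are direct sums of members of one finite list. Hence $\bigcap_h\ker\chi_h$ is open. Let $\tilde K$ be its fixed field. Since pull-back by $\gamma\in\Gamma$ permutes the $A_h$, any extension of $\gamma^*$ to $\bar K$ preserves $\tilde K$.
\end{proof}

Let $F'$ be a finite extension of $F$ over which $A$ is identified with $A_0$, and let $T'$ be a variety with function field $F'$. The point $s$ becomes a rational map $s:T'\dashrightarrow A_0$. The next lemma says that it varies as much as possible. For hyperk\"ahler manifolds, compare the theorem of Amerik and Cantat on Betti maps \cite{AC}.

\begin{lem}\label{var}
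The map $s:T'\dashrightarrow A_0$ is generically finite onto its image. For $n\geq1$, every $g^n$-invariant element of $K$ belongs to $F$.
\end{lem}
\begin{proof}
We may enlarge $F'$ so that $Z$ has an $F'$-point. The inclusion of $A_0$ into $\Pic^0(Z)$ is then given by a line bundle. After shrinking $T'$ we have the following situation. The map $T'\to T_k$ is quasi-finite, $Y'=Y\times_{T_k}T'$ is smooth over $T'$, and $s$ is a morphism. Moreover there is a line bundle $\mathcal{P}$ on $Y'\times A_0$, trivial on $Y'\times\{0\}$, whose pull-back under $(\mathrm{id},s\circ\tau)$ is isomorphic to $D$.

Suppose that $s$ is not generically finite. Then it takes a constant value $\alpha$ on a smooth irreducible locally closed curve $C^\circ\subset T'$. Let $C$ be the smooth completion of $C^\circ$, and put $R^\circ=Y\times_{T_k}C^\circ$. Let $R$ be the functorial resolution of the closure of $R^\circ$ in $Y\times_{T_k}C$. This is a smooth projective variety on which $g$ acts, and $R^\circ$ is an invariant open subset.

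The restriction of $\mathcal{P}$ to $R^\circ\times A_0$ extends to a line bundle on the smooth variety $R\times A_0$. Let $\mathcal{P}_\alpha$ and $\mathcal{P}_0$ be its restrictions to $R\times\{\alpha\}$ and $R\times\{0\}$. The bundle $\mathcal{P}_\alpha\otimes\mathcal{P}_0^{-1}$ is numerically trivial on $R$, and it is isomorphic to $D$ on $R^\circ$. Therefore $D$ is numerically equivalent on $R$ to a divisor supported in $R\setminus R^\circ$. Some power $g^j$, $j\geq1$, fixes every component of $R\setminus R^\circ$. Using (\ref{transv}) we get
\[
0\equiv(g^{j*}-1)D\equiv j\mu\,q(h_0^*L,L)\,L\qquad\text{on }R .
\]
But $q(h_0^*L,L)\neq0$, and $L\not\equiv0$ on $R$ because $\pi$ is not constant there. This contradiction proves the first statement.

It follows that $\dim\varphi(G)=\dim A\geq a=\dim Z$. By Lemma~\ref{fibre}, $G$ has a dense orbit on the geometric generic fibre of $\tau$. As $G$ is connected, it is also the closure of $\langle g^n\rangle$. So a $g^n$-invariant function is constant on that fibre. It is thus algebraic over $F$, and belongs to $F$.
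\end{proof}

\subsection{Kummer structure}\label{sskummer}
We need two classical facts about a smooth complex projective variety. First, its group of birational self-maps acts on each space of pluricanonical forms through a finite group \cite[Theorem~14.10]{Ue}. Second, if its Kodaira dimension is zero, then its Albanese map is surjective with connected fibres \cite[Theorem~1]{Ka}.

\begin{prop}\label{kummer}
Under assumptions {\rm(V1)--(V3)}, the variety $Y$ is Kummer.
\end{prop}
\begin{proof}
Let $\tilde Y$ be a smooth projective variety over $k$ with function field $\tilde K$. Let $\tilde\Gamma$ be the group of all automorphisms of $\tilde K$ that extend elements of $\Gamma$. By Lemma~\ref{isotriv}, the points $s_1$ and $s_{h_0}$ define rational maps $\tilde Y\dashrightarrow A_0$. By Lemma~\ref{var}, the subfields of $\tilde K$ that they generate have the same algebraic closures as $F$ and $h_0^*F$. Lemma~\ref{trans} then shows that
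\[
(s_1,s_{h_0}):\tilde Y\dashrightarrow A_0\times A_0
\]
is generically finite onto its image. Hence so is the Albanese map of $\tilde Y$. In particular $\tilde Y$ has a non-zero holomorphic form of top degree.

Suppose that the Kodaira dimension of $\tilde Y$ is positive. A ratio of two independent pluricanonical forms of the same weight is then a non-constant function fixed by a finite index subgroup of $\tilde\Gamma$. Its minimal polynomial over $K$ has a non-constant coefficient $f$, and $f$ is fixed by a finite index subgroup of $\Gamma$. This subgroup contains a power of $g$, so $f\in F$ by Lemma~\ref{var}. It also contains a transverse element $h$, so $f=h^*f\in F\cap h^*F=k$. This is a contradiction.

The Kodaira dimension is therefore zero. The Albanese map $\tilde Y\to J$ is surjective, generically finite and has connected fibres, so it is birational. Birational self-maps of an abelian variety are automorphisms. Thus $\tilde\Gamma$ acts regularly on $J$, and $Y$ is birational to $J/\Delta$ with $\Delta=\Gal(\tilde K/K)$.
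\end{proof}

\subsection{The uniform bound}
We return to the family $\Xc\to B$, and measure degrees with a fixed relatively ample line bundle.

\begin{thm}\label{main}
For every Lorentzian action there is a constant $N$ with the following property. For each $b\in B$, the periodic points of $X_b$ are contained in a union of at most $N$ periodic subvarieties of $X_b$ of degree at most $N$, each of which is a point, a Kummer subvariety or a null subvariety.
\end{thm}
\begin{proof}
By Noetherian induction it suffices, given a subvariety $B_1\subset B$, to find a constant that works on a dense open subset of $B_1$. Let $\Sigma$ be the Zariski closure of the set of all periodic points lying over $B_1$. It is invariant, and periodic points are dense in each of its components. If no component dominates $B_1$, there is nothing to prove.

Choose a dominant generically finite map $B'\to B_1$, with $B'$ irreducible, such that the components of the generic fibre of $\Sigma\times_{B_1}B'\to B'$ are geometrically irreducible. After shrinking $B'$, the set $\Sigma\times_{B_1}B'$ is a union of subvarieties $V_1,\ldots,V_r$ that are flat over $B'$ and have integral fibres. They are permuted by $\Gamma$. Each $V_j$ is generically finite over a component of $\Sigma$ and dominates it, so periodic points are dense in $V_j$. By Proposition~\ref{kummer}, the geometric generic fibre $Y_j$ of $V_j$ is a point, null or Kummer.

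The dimension, the degree and the constant in (\ref{fujiki}) are the same for all fibres of $V_j$. If $Y_j$ is Kummer, this is witnessed by finitely many data: the variety $J$, the group $\Delta$, a birational map, and lifts of finitely many generators of a finite index subgroup of $\Gamma$. These data spread out over a further generically finite cover of $B'$, and show that the general fibre of $V_j$ is Kummer. The image of this cover contains a dense open subset of $B_1$, over which the fibres of $V_1,\ldots,V_r$ are the required subvarieties.
\end{proof}

\section{Periodic points on Wehler surfaces}
Consider the action of $\Lambda$ on the family of all non-degenerate Wehler surfaces. Take $\pi=x_1$ and $g=\sigma_2\sigma_3$, so that $L=\ell_1$. By (\ref{classes}), the orbit of $L$ spans $W=\langle\ell_1,\ell_2,\ell_3\rangle$. The intersection form has $\ell_i^2=0$ and $\ell_i\cdot\ell_j=2$ for $i\neq j$, so its signature is $(1,2)$. On $W/\Rb\ell_1$ one finds
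\[
g^*\ell_2=3\ell_2-2\ell_3,\qquad g^*\ell_3=2\ell_2-\ell_3 ,
\]
hence $g^*$ is unipotent and non-trivial. The action is thus Lorentzian. There are no null subvarieties because $\ell_1+\ell_2+\ell_3$ is ample, and no periodic curves by Lemma~\ref{basic}. According to Theorem~\ref{main}, a non-degenerate surface either has at most $N$ periodic points or is Kummer. It remains to identify the second case.

\begin{prop}\label{ident}
A non-degenerate Wehler surface $X$ that is Kummer is a summation surface, and it is isomorphic to $J_E/\{\pm1\}$.
\end{prop}
\begin{proof}
Let $u:J\dashrightarrow X$ be the map given by the Kummer structure, with group $\Delta$. The translations in $\Delta$ form a subgroup normalized by all the lifts. Dividing by it, we assume that $\Delta$ contains no non-trivial translation.

\noindent\underline{Step 1}. We show that $X\cong J/\Delta$. The lifts act on the closure of the graph of $u$ in $J\times X$. They permute the finitely many curves of this surface that are contracted to points of $J$. The image of such a curve in $X$ would be a periodic curve, so there are none, and $u$ is a morphism. A curve contracted by $u$ would have negative self-intersection, which is impossible on an abelian surface. So $J/\Delta\to X$ is finite and birational. It is an isomorphism because $X$ is normal.

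\noindent\underline{Step 2}. We show that $|\Delta|\leq2$. Let
\[
J\xrightarrow{\;p_i\;}E_i\xrightarrow{\;y_i\;}\Pb^1
\]
be the Stein factorization of $x_i\circ u$. A general fibre of $p_i$ is a smooth curve with self-intersection zero, hence a translate of an elliptic subgroup. So $E_i$ is an elliptic quotient of $J$. The three subgroups are distinct since $\ell_i\cdot\ell_j>0$. The linear part of an element of $\Delta$ preserves their three tangent lines, so it is a scalar.

By adjunction, the smooth locus of $X$ carries a nowhere vanishing $2$-form. Its pull-back is defined outside a finite subset of $J$, and extends to a non-zero $\Delta$-invariant $2$-form. The scalars are therefore $\pm1$, and $|\Delta|\leq2$.

\noindent\underline{Step 3}. For $i\neq j$ we compute the degree of $(x_i,x_j)\circ u$ in two ways:
\[
2|\Delta|=\deg y_i\cdot\deg y_j\cdot\deg(p_i,p_j).
\]
Since $\deg y_i\geq2$, it follows that $|\Delta|=2$, that $\deg y_i=2$, and that $(p_i,p_j):J\to E_i\times E_j$ is an isomorphism. Place the origin of $J$ at a fixed point of $\Delta$, and the origin of $E_i$ at its image. Then $\Delta=\{\pm1\}$, the $p_i$ are homomorphisms and the $y_i$ are even. Write $p_3=\phi_1p_1+\phi_2p_2$ with homomorphisms $\phi_i:E_i\to E_3$. These are isomorphisms because $(p_2,p_3)$ and $(p_1,p_3)$ are. With $E=E_3$, the map $(-\phi_1p_1,-\phi_2p_2,p_3)$ identifies $J$ with $J_E$, and identifies $u$ with the map of Example~\ref{sum}.
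\end{proof}

Together with Example~\ref{sum}, this proves our main result.

\begin{thm}\label{wehler}
There is an absolute constant $N$ such that every non-degenerate Wehler surface $X$ satisfies exactly one of the following:
\begin{itemize}
\item at most $N$ points of $X$ have a finite $\Lambda$-orbit;
\item $X$ is a summation surface. It is then isomorphic to $J_E/\{\pm1\}$, it has $16$ singular points, and its periodic points are the images of the torsion points of $J_E$.
\end{itemize}
\end{thm}

\begin{cor}\label{flst}
The bound $N$ holds for all smooth non-degenerate Wehler surfaces, and for all the surfaces $M_\lambda$ with $\lambda\in\Cb^*$.
\end{cor}
\begin{proof}
The first statement is immediate. The forms of degree $(2,2)$ given by $1+x_1^2x_2^2$, $\lambda x_1x_2$ and $x_1^2+x_2^2$ have no common zero, so by symmetry $M_\lambda$ is non-degenerate. It suffices to show that it has fewer than $16$ singular points.

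At a singular point with finite coordinates one finds $x_1^2=x_2^2=x_3^2$. Call this number $t$ and put $v=x_1x_2x_3$. Then
\[
2t+2v^2+\lambda v=0,\qquad 3t+v^2+\lambda v=0 .
\]
Hence $t=v^2$, and either $v=0$ or $v=-\lambda/4$. This leaves the origin and at most four other points. A point $(\infty,x_2,x_3)$ of $M_\lambda$ with $x_2,x_3$ finite has $x_2^2x_3^2=-1$. It is smooth, because the derivative of the equation with respect to $1/x_1$ is $\lambda x_2x_3\neq0$ there. The only points with at least two infinite coordinates are $(\infty,\infty,0)$ and its permutations. So there are at most eight singular points.
\end{proof}

Let $\Lambda_N$ be the intersection of all subgroups of $\Lambda$ of index at most $N$. It has finite index, and by Theorem~\ref{wehler} it fixes every periodic point that does not lie on a summation surface. All such points therefore belong to finitely many algebraic families, namely the components of the fixed locus of $\Lambda_N$. These take the place of the four families and the $45$ exceptional orbits of \cite{LT}. As a consequence, the words ``very general'' in \cite[Theorem~A]{CD} can be replaced by ``general''.

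\begin{cor}
The surfaces that have a finite orbit form a proper Zariski closed subset of $\mathcal{B}$, defined over $\Qb$. On every other non-degenerate Wehler surface all orbits are Zariski dense.
\end{cor}
\begin{proof}
On a summation surface, the image of $0\in J_E$ is fixed by $\Lambda$. So a surface has a finite orbit if and only if it contains a point fixed by $\Lambda_N$. The fixed locus of $\Lambda_N$ in the total space is closed and defined over $\Qb$, and so is its image under the projective morphism to $\mathcal{B}$. This image is not all of $\mathcal{B}$, since a very general surface has no finite orbit \cite[Theorem~A]{CD}. The last statement follows from the absence of periodic curves.
\end{proof}

\begin{rmk}
The examples of \cite{FLST} show that $N\geq288$. For fixed $n$, the assertion that each $M_\lambda$ has at most $N$ points in orbits of size at most $n$ is a first order statement about fields. It therefore also holds over $\overline{\mathbb{F}}_p$ for all primes $p$ that are large in terms of $n$, with the same $N$.
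\end{rmk}

We finish with two other applications of Theorem~\ref{main}. A group of automorphisms of a smooth projective surface is \emph{non-elementary} if its image in the orthogonal group of the N\'eron--Severi lattice is not virtually abelian. An automorphism is \emph{parabolic} if it acts on this lattice with infinite order and spectral radius one. A parabolic automorphism preserves a fibration by curves of genus one and, unless the surface is abelian, acts on the base with finite order \cite{Gi,CF}.

\begin{thm}\label{surfaces}
Let a finitely generated group $\Gamma$ act fibrewise on a smooth projective family $\Xc\to B$ of irreducible surfaces. Assume that on every fibre the action is non-elementary and contains a parabolic automorphism. Then there is a constant $N$ such that each fibre either is Kummer or has at most $N$ periodic points outside its periodic curves.
\end{thm}
\begin{proof}
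By Noetherian induction we may take $B$ irreducible and replace it by a generically finite cover of a dense open subset. The geometric generic fibre $X$ has the same N\'eron--Severi lattice as a very general fibre, with the same action of $\Gamma$. If $X$ is abelian, so is the general fibre, and it is Kummer.

Otherwise some power $g$ of a parabolic element is unipotent on the lattice and preserves each curve of a genus one fibration of $X$. A projective embedding of the base of this fibration gives $\pi$. The stabilizer of the isotropic line $\Rb L$ in the orthogonal group of the lattice is virtually abelian, so $\Gamma$ does not preserve this line. By the Hodge index theorem, the intersection form on $W$ has signature $(1,\rho)$ with $\rho\geq1$, and $W^\perp$ is negative definite. Thus $g^*$ is trivial on $W^\perp$, and non-trivial on $W$. A Lorentzian plane has no non-trivial unipotent isometry, so $\rho\geq2$.

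These data spread out to a Lorentzian action over a generically finite cover of an open subset of $B$. The fibres are not null, since $q$ is their intersection form. The subvarieties given by Theorem~\ref{main} are therefore points, periodic curves, or Kummer fibres.
\end{proof}

\begin{eg}
Consider a smooth projective family of irreducible holomorphic symplectic manifolds over a connected base, with a fibrewise action of $\Gamma$. Assume that the action is non-elementary, and that a parabolic element preserves each fibre of a morphism $\pi$ that restricts to a Lagrangian fibration on every member. Here both notions refer to the Beauville--Bogomolov form. Taking this form for $q$, the argument just given shows that the action is Lorentzian, and by Fujiki's formula the members are not null. Hence on every member that is not Kummer, the periodic points lie on boundedly many proper subvarieties of bounded degree. If $W$ contains a class that is ample on all members, these subvarieties are points or Kummer varieties of even dimension.
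\end{eg}

\end{document}
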